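\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{conj}{Conjecture}
\renewcommand{\theconj}{\Alph{conj}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\def\O{\mathcal O}
\def\P{\mathbb P}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\DC{\mathbf D}
\def\Hom{\operatorname{Hom}}
\def\hom{\operatorname{hom}}
\def\Ext{\operatorname{Ext}}
\def\ext{\operatorname{ext}}
\def\Cone{\operatorname{Cone}}
\def\Stab{\operatorname{Stab}}
\def\ch{\operatorname{ch}}
\def\rk{\operatorname{rk}}
\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{Massless D-branes, monodromy, and geometric engineering on compact Calabi--Yau 3-folds}
\author{Claude}
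\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study B-type D-branes that become massless on a simply connected projective Calabi--Yau 3-fold $X$, with $\Pi$-stability understood in the sense of Bridgeland. For every such $X$ we construct a boundary locus of the large volume component of the stability manifold where the massless branes are exactly those generated by $\O_X$, and we prove that the monodromy is the spherical twist. For a K3-fibration with primitive fiber class we construct a second locus, where the massless branes are those generated by pullbacks from the base, and we determine its monodromies. Near it the light stable branes form exactly the soliton spectrum of pure $\mathcal N=2$ $\mathrm{SU}(2)$ Seiberg--Witten theory, at weak and at strong coupling, and a mass gap separates them from all other branes on $X$. The proofs rest on two Yang--Mills estimates that are uniform in the rank.
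\end{abstract}

\section{Background}

At large radius a B-type D-brane on a Calabi--Yau 3-fold $X$ can be pictured as a stable bundle on a subvariety. This picture fails at the singular points of the K\"ahler moduli space, where some branes lose their mass. There one has to work in the bounded derived category $\DC(X)$ and select the physical branes by $\Pi$-stability \cite{DFR}.

Bridgeland \cite{Br} made this precise. A {\em stability condition} $\sigma=(\cP,Z)$ consists of a central charge $Z\colon K_{\rm num}(X)\to\C$ and categories $\cP(\phi)$ of semistable branes of phase $\phi$, such that every object has a Harder--Narasimhan (HN) filtration. We also write $\sigma=(\cA,Z)$, where $\cA=\cP(0,1]$ is the heart. The mass of an object is the sum of $|Z|$ over its stable factors. We always require the support property on all of $K_{\rm num}(X)$.

For compact $X$, stability conditions near large volume were first constructed in examples \cite{BMS,Li19,FKLR}, and then in general by Li \cite{Li26}; see also \cite{LLL,Ch,CF,OA}. We write $\Stab^\dagger(X)$ for the connected component containing Li's family. Gepner points have been constructed as well \cite{OA,ALT}. Boundary points with massless objects have been studied for surfaces \cite{BrK3,RV,Chou} and for local Calabi--Yau geometries \cite{BM}, and there is a general theory of their neighborhoods \cite{BPPW}. Geometric engineering of BPS spectra has been analyzed in detail in non-compact models \cite{CDMMS}. In this paper we construct the conifold and Seiberg--Witten points on the compact 3-fold itself.

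We first fix some terminology. Throughout, $X$ is a smooth, simply connected, complex projective 3-fold with $K_X=0$, and $H$ is a very ample divisor. We write $\O=\O_X$, $\O(k)=\O(kH)$, $\hom=\dim\Hom$, $\ext=\dim\Ext$, and
$$b=H^2\ch_1,\qquad e=H\ch_2,\qquad \mu=b/(H^3\rk),\qquad \chi=\chi(\O,-).$$
The letters $C$ and $c$ denote positive constants that may change from line to line. They never depend on the object under discussion.

Define the {\em size} of $E\in\DC(X)$ as $\ell(E)=\sum_{i=0}^3\sum_j h^j(E(-i))$. It is subadditive in triangles. Since $\bigoplus_{i=0}^3\O(i)$ is a classical generator \cite{Or}, we have $\ell(E)\ge1$ for $E\ne0$. For fixed $B$, the total dimensions of $\Ext^*(B,E)$ and $\Ext^*(E,B)$ are at most $C\ell(E)$, and hence $\|[E]\|\le C\ell(E)$. The mass-Hom bound of \cite{HLR}, proved for Li's family in \cite[Theorem 7.5]{LLL}, persists on a connected component. With Serre duality it gives, for each $\sigma\in\Stab^\dagger(X)$,
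\begin{equation}\label{mh}
\ell(E)\le C|Z(E)|\qquad\text{for all semistable }E.
\end{equation}

We will use three standard facts.
\begin{itemize}
\item[(F1)] Put $\|W\|_\sigma=\sup|W(E)|/|Z(E)|$, over stable $E$. If $\|Z'-Z\|_\sigma<\sin\pi\eta$ with $\eta<1/8$, then $Z'$ is the charge of a stability condition in the same component whose slicing is at distance $<\eta$ from that of $\sigma$. Stability conditions with equal charges at distance $<1$ coincide \cite{Br,BrK3}.
\item[(F2)] If $E\in\cA$ is semistable, then $\Re Z\ge-|Z(E)|$ on its subobjects and $\Re Z\le|Z(E)|$ on its quotients.
\item[(F3)] If $Z$ is a stability function on two bounded hearts with $\cA'\subset\langle\cA[1],\cA,\cA[-1]\rangle$, then $\cA'=\cA$. Indeed, the outer $\cA$-truncations of an object of $\cA'$ lie in $\cA'\cap\cA[\pm1]$, which the sign of $Z$ forces to vanish.
\end{itemize}

\section{Monodromy}

For a spherical object $S$, let $T_S(E)=\Cone(\operatorname{RHom}(S,E)\otimes S\to E)$ be its twist \cite{ST}. We consider two predictions. The first combines Conjectures 1 and 2 of \cite{K}, and goes back to Kontsevich, Horja and Morrison.

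\begin{conj}
At a generic point of the primary component of the discriminant, the massless branes are those generated by $\O$, and the monodromy is $T_\O$.
\end{conj}

The second is the case of Conjectures 3 and 4 that is tested in \cite{K}. It is due to Aspinwall, Horja and Karp \cite{AHK,Ho}.

\begin{conj}
When a K3-fibration $\pi\colon X\to\P^1$ collapses onto its base, the massless branes are those generated by $\pi^*\DC(\P^1)$, and the monodromy is $\mathbf H(E)=\Cone(\pi^*\pi_*E\to E)$.
\end{conj}

The evidence in \cite{K,AHK,AK} consists of an identity between functors and a derivation of the Seiberg--Witten spectrum. That derivation assumes the conjectures, and compares only branes built from the base. A proof has to produce stability conditions on all of $\DC(X)$ near the singular point, and to show that no other brane interferes.

We formulate this as follows. Let $\cN\subset\DC(X)$ be a thick subcategory, $\Sigma$ a subset of $\Stab(\cN)$, and $Z_0$ a charge vanishing on $\cN$. A pair $(\tau,Z)$ with $\tau\in\Sigma$ is {\em matched} if $Z|_\cN=\epsilon Z_\tau$ for some $\epsilon>0$. We say that $\cN$ {\em becomes massless at $Z_0$ along $\Sigma$} if there is a continuous family $\sigma(\tau,Z)\in\Stab^\dagger(X)$, with charge $Z$, of the following kind. For each compact $K\subset\Sigma$ there is $\rho>0$ such that the family is defined for all matched pairs with $\tau\in K$ and $\|Z-Z_0\|<\rho$, and for these pairs:
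\begin{itemize}
\item[(M1)] an object of $\cN$ is $\sigma(\tau,Z)$-stable of phase $\phi$ if and only if it is $\tau$-stable of phase $\phi$;
\item[(M2)] every $\sigma(\tau,Z)$-stable object outside $\cN$ has mass at least $\rho$.
\end{itemize}
Thus, for $\tau\in K$, the mass of an object tends to zero as $Z\to Z_0$ exactly when the object lies in $\cN$. An autoequivalence $\Phi$ preserving $\cN$, $\Sigma$ and $Z_0$ {\em is a monodromy} if
$$\sigma(\Phi\tau,Z\circ\Phi^{-1})=\Phi\,\sigma(\tau,Z)$$
whenever both sides are defined. In that case, continuation along a path from $(\tau,Z)$ to $(\Phi\tau,Z\circ\Phi^{-1})$ relabels all stable branes by $\Phi$, including the heavy ones.

\begin{thm}\label{t1}
Let $\cN$ be generated by $\O$, and let $\Sigma\cong\C$ parametrize the phase and mass of $\O$. For every large integer $s$, and every $A$ large in terms of $s$, the category $\cN$ becomes massless along $\Sigma$ at
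$$Z_0=-\chi+A\,b+i(e+sb),$$
and $T_\O$ is a monodromy. In particular $T_\O$ preserves $\Stab^\dagger(X)$.
\end{thm}

For example, the theorem applies to the usual conifold periods $Z_0+\zeta\rk+\frac{\zeta\log\zeta}{2\pi i}\chi$ with $\zeta$ small. One counterclockwise turn of $\zeta$ acts by $T_\O$. The last assertion of the theorem is not automatic, since other spherical twists on the quintic move components \cite{No,OY}.

Now let $\pi\colon X\to\P^1$ be a K3-fibration with fiber $F$, and let $\cN$ be generated by $\pi^*\DC(\P^1)$. The objects $\O$ and $\O(-F)[1]$ generate a heart of $\cN$ equivalent to representations of the Kronecker quiver. Let $\Sigma$ consist of the stability conditions on $\cN$ whose heart, after a rotation, is obtained from this one by finitely many simple tilts. Their charges are the periods of the Seiberg--Witten differential \cite[\S12]{BS}, although our proofs do not use this.

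\begin{thm}\label{t2}
Suppose that $F$ is primitive in $H^2(X,\Z)$. For every large $A'$, the category $\cN$ becomes massless along $\Sigma$ at
$$Z_0=-\chi+\frac{2b}{H^2F}+A'\,HF\ch_1+ie.$$
The functors $T_\O$, $T_{\O(-F)}$ and $\mathbf H$ are monodromies. Up to shift, the light stable branes are either a monopole and a dyon, or an infinite tower of dyons together with a $\P^1$ of W-bosons, as listed in Section \ref{s:spec}.
\end{thm}

The hypothesis holds whenever $\pi$ has a section. So it covers the model of \cite{K}, the resolved octic in $\P^4_{\{2,2,2,1,1\}}$. To our knowledge Theorem \ref{t1} is new even for the quintic, and Theorem \ref{t2} even for this octic.

Both theorems concern Bridgeland's manifold, which has larger dimension than the K\"ahler moduli space. We do not prove that the locus cut out by the mirror periods passes through our neighborhoods. We also do not treat other types of contraction.

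Section \ref{s:flat} proves two estimates for sheaves. Section \ref{s:crit} reduces both theorems to a single inequality for stable branes of small phase. Sections \ref{s:con} and \ref{s:sw} prove that inequality in the two cases.

\section{Almost flat sheaves}\label{s:flat}

Let $G$ be a $\mu$-stable torsion-free sheaf of rank $n$, and put $\Delta=\ch_1^2-2\rk\ch_2$. Define the {\em energy} of $G$ by
\begin{equation}\label{en}
\cE(G)=\mu b-e=\frac{H\Delta(G)}{2n}+\frac{q(\ch_1G)}{n},\qquad q(\xi)=\frac{(H^2\xi)^2}{H^3}-\frac{H\xi^2}2 .
\end{equation}
The form $q$ is positive definite by the Hodge index theorem. Bogomolov's inequality gives $H\Delta\ge0$ and $e\le\mu b/2$, so $|e|\le\cE$ and $\mu b\le2\cE$. The formula also makes sense for twists $G(\xi)$ by real classes.

The {\em stable factors} of a torsion-free sheaf are the torsion-free Jordan--H\"older factors of its slope HN factors. Its energy is the sum of their energies.

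In this section pointwise norms of bundle maps are Hilbert--Schmidt norms unless stated otherwise, and $\|\cdot\|$ is the resulting $L^2$ norm. No constant depends on the rank.

We need an averaging device. On a compact Riemannian manifold $M$, choose vector fields $v_i$ spanning every tangent space, and let $g_p$ be the time-one flow of $\sum p_iv_i$. For $p$ in a small ball, $p\mapsto g_p(x)$ is a submersion for every $x$. Hence $\int f(g_px)\,dp\le C\int_Mf$ for $f\ge0$. By Fubini's theorem, given a finite measure $\kappa$ on $M$, every bundle-valued form $\Theta$ satisfies
\begin{equation}\label{avg}
\int|g_p^*\Theta|^2d\kappa\le C\|\Theta\|^2
\end{equation}
for a set of $p$ of positive measure.

\subsection{Restriction to spheres}

\begin{prop}\label{sphere}
For every $\mu$-stable $G$ of rank $n$ and every $\xi\in H^2(X,\mathbb R)$,
$$\|\ch_1G\|\le C\cE(G),\qquad n\dist(\xi,H^2(X,\Z))^2\le C\cE(G(-\xi)).$$
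\end{prop}

\begin{proof}
Taking the double dual does not increase the energy, so assume $G$ reflexive. By \cite{BaS} it has a Hermite--Einstein metric with $L^2$ curvature away from its finitely many singular points. The trace-free curvature satisfies the Chern--Weil identity $\|\Theta_0\|^2={\rm const}\cdot H\Delta(G)/n$. The singular points do not contribute: one can replace the K\"ahler form by uniformly bounded cohomologous forms that vanish near them and converge to it pointwise elsewhere.

By the Hurewicz theorem, $H_2(X,\Z)$ is generated by finitely many $C^\infty$ maps $f\colon\P^1\to X$. For almost every $p$ the spheres $g_pf$ avoid the singular points. By (\ref{avg}) we can choose $p$ so that the pullback of $\Theta_0$ to each of them has squared norm at most $CH\Delta/n$.

On each sphere the pulled-back connection defines a holomorphic bundle. By Grothendieck's theorem it is $\bigoplus\O(a_i)$. Let $\bar a$ be the mean of the integers $a_i$. The Atiyah--Bott inequality \cite{AB} bounds the squared norm of the trace-free curvature below by a constant times
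$$\sum(a_i-\bar a)^2\ge\tfrac n2\dist(\bar a,\Z).$$
Since $H^2(X,\Z)=\Hom(H_2(X,\Z),\Z)$, we obtain
$$n\dist(\ch_1G/n,H^2(X,\Z))\le CH\Delta(G)/n.$$

If $0$ is a nearest lattice point to $\ch_1G/n$, this gives the first claim. Otherwise $\|\ch_1G\|\ge cn$, and the claim follows from the term $q$ in (\ref{en}). The second claim follows from the triangle inequality and (\ref{en}), because the distance to the lattice is bounded.
\end{proof}

\subsection{Restriction to surfaces}

The next lemma is an $L^2$ version of Gromov's observation that almost flat bundles on simply connected manifolds are trivial \cite{Gr,Lis}.

\begin{lem}\label{frame}
Let $V$ be a Hermitian bundle of rank $n$ on a compact simply connected manifold, with a unitary connection of curvature $\Theta$. There is a smooth bundle map $f\colon V\to\C^n$ of operator norm at most $1$ with
$$\|\nabla f\|^2+\|1-f^*f\|^2\le C\|\Theta\|^2.$$
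\end{lem}

\begin{proof}
Cover the manifold by finitely many closed balls $U_a$, with a partition of unity $\chi_a$. Choose paths from $x\in U_a$ to a base point, smoothly in $x$. Parallel transport gives unitary trivializations $f_a$. On an overlap the two paths are homotopic. After covering the overlap by finitely many small sets, the homotopies can also be chosen smoothly in $x$.

The variation of parallel transport is the integral of a unitary conjugate of the curvature. So $|\nabla f_a|$ and $|f_a-f_{a'}|$ are bounded by constants times the integrals of $|\Theta|$ over the paths and homotopies. By Cauchy--Schwarz their squared $L^2$ norms are at most $\int|\Theta|^2d\kappa$, for a finite measure $\kappa$ independent of $V$.

Put $f=\sum\chi_af_a$. On $U_{a'}$ we have $\nabla f=\sum\chi_a\nabla f_a+\sum d\chi_a\,(f_a-f_{a'})$ and $|1-f^*f|\le2|f-f_{a'}|$. This proves the estimate with $\int|\Theta|^2d\kappa$ on the right. Apply it to $g_p^*V$, with $p$ as in (\ref{avg}), and transport the result back.
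\end{proof}

\begin{lem}\label{semi}
Let $V$ be a Hermite--Einstein bundle of rank $n$ on a simply connected compact K\"ahler surface $Y$. Then $h^0(V\otimes K_Y)\le n\,p_g(Y)+C\|\Theta\|^2$.
\end{lem}

\begin{proof}
The Bochner formula for a holomorphic section $v$ of $V\otimes K_Y$ involves only the mean curvature. With Moser iteration it gives
\begin{equation}\label{sup}
\sup|v|^2\le C(1+|\mu(V)|)^2\|v\|^2 .
\end{equation}
Hence $h^0\le Cn(1+|\mu|)^2$. This suffices if $|\mu|\ge1$, because $n\mu^2\le C\|\Theta\|^2$.

Let $|\mu|\le1$. Then (\ref{sup}) bounds the operator norm of evaluation at each point. So any orthonormal holomorphic sections $v_i$ satisfy $\sum\|\alpha v_i\|^2\le C\|\alpha\|^2$ for every bundle map $\alpha$ defined on $V$.

Take $f$ from Lemma \ref{frame}. Let $v_1,\dots,v_m$ be an orthonormal basis of the holomorphic sections $v$ for which $fv$ is orthogonal to $H^0(K_Y)^n$. Then $m\ge h^0-np_g$. The spectral gap of $\bar\partial$ on $K_Y$ gives $\|fv_i\|\le C\|(\bar\partial f)v_i\|$. Therefore
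$$m\le2\sum\|fv_i\|^2+2\sum\|(1-f^*f)v_i\|^2\le C\|\Theta\|^2.\qedhere$$
\end{proof}

\begin{prop}\label{sect}
For every $k\ge1$ there is $C$ with the following property. Let $G$ be a torsion-free sheaf on $X$. If $H^1(G(-k))=0$, then
$$h^0(G)\ge\rk G-C(\cE(G)+|b(G)|).$$
If $\Ext^1(G,\O(-k))=0$, the same lower bound holds for $\hom(G,\O)$.
\end{prop}

\begin{proof}
Fix a closed ball of smooth surfaces $Y\in|kH|$. They are simply connected by the Lefschetz theorem. Since $p_g$ is constant, the constant of Lemma \ref{semi} is uniform on the ball. The ball is Zariski dense, so we can choose $Y$ in it general with respect to $G$.

Let $G'$ be a stable factor of $G$, and let the stable factors of $G'|_Y$ have ranks $n_j$ and slopes $\mu_j$. Langer's restriction inequality \cite[Theorem 3.1]{La} states that
$$\sum_{i<j}n_in_j(\mu_i-\mu_j)^2\le CH\Delta(G').$$
It follows that $\sum n_j\mu_j^2\le C\cE(G')$. The double duals of these factors are Hermite--Einstein \cite{Do}. The squared norm of the curvature of each is a positive multiple of $n_j\mu_j^2$ minus a positive multiple of $\ch_2$. Double duals do not decrease $\ch_2$. Summed over all factors of $G|_Y$, these squared norms are therefore at most $C\cE(G)$.

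By Serre duality and Lemma \ref{semi}, both $h^2(G|_Y)$ and $\ext^2_Y(G|_Y,\O_Y)$ are at most $p_g\rk G+C\cE(G)$. The corresponding Euler characteristics are $(1+p_g)\rk G+ke\mp k^2b/2$. So the claimed bound holds for $h^0(G|_Y)$ and for $\hom(G,\O_Y)$. The vanishing hypotheses lift these sections and maps to $X$.
\end{proof}

\section{Light and heavy branes}\label{s:crit}

Call a heart {\em finite} if it is equivalent to the category of finite-dimensional modules over a finite-dimensional algebra. Fix $\sigma_*=(\cA,Z_*)\in\Stab^\dagger(X)$. Let $S_1,\dots,S_m$ be spherical objects with linearly independent classes that are $\sigma_*$-stable of phase $0$. Let $\cL_0$ be their extension closure and $\cN$ the triangulated category they generate. It is thick, since $\cL_0[1]$ is a Serre subcategory of $\cA$. Objects of $\cN$ are called {\em light}, and stable objects outside $\cN$ {\em heavy}.

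We write $\cN_\tau(\phi)$ for the slicing of $\tau\in\Stab(\cN)$. Let $\tau_0$ give every $S_i$ phase $0$ and mass $1$.

\begin{thm}\label{crit}
Let $\Sigma\subset\Stab(\cN)$ be connected and contain $\tau_0$. Assume that for each $\tau\in\Sigma$ the heart $\cN_\tau(\psi,\psi+1]$ is finite for a dense set of $\psi$. Let $R$ be a real linear form vanishing on $\cN$, and suppose that for some $c,\eta_0>0$
\begin{equation}\label{gap}
R(E)\ge c|Z_*(E)|\quad\text{for all heavy $\sigma_*$-stable $E$ with }|\phi(E)|<\eta_0.
\end{equation}
Then $\cN$ becomes massless along $\Sigma$ at $Z_0=R+i\Im Z_*$. Every product of the $T_{S_i}^{\pm1}$ that preserves $\Sigma$ is a monodromy.
\end{thm}

The picture of a light sector decoupling from a quotient category is that of \cite{BPPW}. We argue directly, because their support hypothesis is not available here: a heavy brane aligned with the W-boson may bind many light branes.

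\subsection{Splitting off the light part}

Let $\cL$ be a finite heart of $\cN$, with basic projective generator $P$ and basic injective cogenerator $Q$. The length of $N\in\cL$ is $\hom(P,N)=\hom(N,Q)$. Call $B\in\DC(X)$ {\em clean} if $\Hom(\cL,B)=\Hom(\cL[1],B)=0$.

\begin{lem}\label{abs}
Let $E$ be an iterated extension of objects of $\cL$ and of objects $B_i$ with $\Hom(\cL[1],B_i)=0$. Then there is a triangle $N\to E\to B$ with $N\in\cL$, $B$ clean, and $\ell(B)\le C\sum\ell(B_i)$. The object $N$ represents $\Hom(-,E)$ on $\cL$.
\end{lem}

\begin{proof}
The functor $\Hom(-,B_i)$ is left exact on $\cL$. So it is represented by some $N_i\to B_i$, where $N_i$ has length $\hom(P,B_i)\le C\ell(B_i)$. The cone is clean, because $\Ext^1(P,N_i)=0$. We may therefore assume that every factor of $E$ is clean or simple in $\cL$.

Build the triangle one factor at a time. Adding a factor replaces $B$ by an extension $B'$ of that factor by $B$. If the factor is clean, so is $B'$. If it is a simple object $S$ and the extension splits, we move $S$ into $N$ and keep $B$. If it does not split, then $B'$ is clean and $\ext^1(P,B')=\ext^1(P,B)-1$. The last case occurs at most $\sum\ext^1(P,B_i)$ times, which bounds $\ell(B)$. The final assertion holds because $B$ is clean.
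\end{proof}

\begin{lem}\label{real}
Let $R'$ be a real linear form that is positive on the $S_i$ and satisfies (\ref{gap}). Put $Z'=R'+i\Im Z_*$. Then $(\cA,Z')\in\Stab^\dagger(X)$. Its heavy objects satisfy $\ell(E)\le C|Z'(E)|$, where $C$ depends on $R'$ only through $c$ and $\eta_0$.
\end{lem}

\begin{proof}
We may take $\eta_0<1/4$. The function $Z'$ is a stability function on $\cA$. Let $E\in\cA$ be $Z'$-semistable. Cut its $\sigma_*$-HN filtration into a subobject with phases $>1-\eta_0$, a quotient with phases $<\eta_0$, and a middle part. The mass of the middle part is at most $\Im Z'(E)/\sin\pi\eta_0$. On the other two parts we use (F2) and (\ref{gap}). Together with (\ref{mh}), this shows that the heavy $\sigma_*$-stable factors of $E$ have total size at most $C|Z'(E)|$. It also shows that there are at most $|Z'(E)|/\min R'(S_i)$ light factors.

After shrinking $c$, the hypotheses hold on the whole segment from $\Re Z_*$ to $R'$. So the support property is uniform along it, and (F1) lifts it in finitely many steps. By (F3) the heart remains $\cA$. Finally, a heavy $E\in\cA$ has $\Hom(\cL_0[1],E)=0$, so Lemma \ref{abs} applies with $N=0$.
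\end{proof}

\subsection{Proof of Theorem \ref{crit}}

{\em Step 1: the quotient.} The Serre quotient $\cA/\cL_0[1]$ is a bounded heart in $\DC(X)/\cN$, and $Z_0$ is a stability function on it by (\ref{gap}). Fix $E\in\cA$, and consider its subobjects on which $R$ is below a given bound. Cut each into three parts as in Lemma \ref{real}. The top and middle parts have $\sigma_*$-mass bounded in terms of $E$. By (\ref{gap}) the bottom part then has bounded mass too. So only finitely many classes occur. The HN polygon of $E$ is thus polyhedral on the left, and HN filtrations exist \cite[\S3]{Ba}. Let $\overline\cP$ be the resulting slicing, and let $\overline E$ denote the image of $E$ in the quotient.

{\em Step 2: adapted stability conditions.} Put $\eta=1/100$. Write $\Re_\phi z$ and $\Im_\phi z$ for the real and imaginary parts of $\exp(-i\pi\phi)z$. Let $Z|_\cN=\epsilon Z_\tau$. We call $\sigma=(\cP,Z)\in\Stab^\dagger(X)$ {\em $C$-adapted to $\tau$} if:
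\begin{itemize}
\item[(a)] (M1) holds;
\item[(b)] every heavy $E$ of phase $\phi$ lies in a triangle $N\to E\to B$ with $N\in\cN_\tau(\phi-\eta,\phi]$, $\Hom(\cN_\tau(>\phi),B)=0$, and
$$\ell(B)+|\Im_\phi Z_\tau(N)|\le C\Re_\phi Z_0(E);$$
\item[(c)] the image of $\cP(\phi)$ lies in $\overline\cP[\phi-\eta,\phi+\eta]$.
\end{itemize}
In (b) we have $Z(E)=Z_0(E)+(Z-Z_0)(B)+\epsilon Z_\tau(N)$. Suppose $\|Z-Z_0\|$, and hence $\epsilon$, is small in terms of $C$ and $\tau$. Taking $\Im_\phi$ and $\Re_\phi$ gives
\begin{equation}\label{align}
\Big|\tfrac1\pi\arg Z_0(E)-\phi\Big|\le\eta,\qquad |Z(E)|\ge\frac{\ell(B)}{2C}+\frac\epsilon2m_\tau(N),
\end{equation}
where $m_\tau$ is the $\tau$-mass. Since $B\ne0$, this implies (M2).

Call $\tau$ {\em reached} if there are $C$ and a linear form $W$ extending $Z_\tau$ such that, for all small $\epsilon$, some $C$-adapted stability condition has charge $Z_0+\epsilon W$.

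The point $\tau_0$ is reached. Take $W$ real, and apply Lemma \ref{real} to $R+\epsilon W$. Condition (a) holds because the $S_i[1]$ are simple in $\cA$, and (b) holds with $N=0$. For (c), let $E\in\cA$ be semistable of phase $\phi$. A subobject of $\overline E$ lifts to a subobject of $E$, whose stable factors have phases at most $\phi$. By (\ref{align}) its $Z_0$-phase is at most $\phi+\eta$. Quotients are treated in the same way.

{\em Step 3: propagation.} Let $\tau$ be reached. Let $\tau'\in\Sigma$ be at distance $<\eta$ from $\tau$, with $\|Z_{\tau'}-Z_\tau\|_\tau<\frac14\sin\pi\eta$. We claim that there are $C'$ and $\rho$, locally uniform in $\tau'$, such that every matched $(\tau',Z')$ with $\|Z'-Z_0\|<\rho$ has a $C'$-adapted stability condition. The allowed step from $\tau$ to $\tau'$ does not depend on $C$.

Write $Z'|_\cN=\epsilon Z_{\tau'}$, and let $\sigma$ be adapted to $\tau$ with charge $Z=Z_0+\epsilon W$. By (\ref{align}),
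$$\|Z'-Z\|_\sigma\le2\|Z_{\tau'}-Z_\tau\|_\tau+O(\rho)<\sin\pi\eta .$$
So (F1) gives $\sigma'=(\cP',Z')$ at distance $<\eta$ from $\sigma$. We check the three conditions.

(a) Let $N$ be $\tau'$-semistable of phase $\phi$. Its $\sigma'$-stable factors lie in $\cP(\phi-3\eta,\phi+3\eta)$. By (\ref{align}), $\Re_\phi Z_0$ is non-negative on this category and vanishes only on light objects. Since $Z_0(N)=0$, all these factors are light. The first $\sigma'$-HN factor of $N$ is then a subobject of $N$ in $\cN_{\tau'}(\phi-\frac12,\phi+\frac12]$, so its phase is at most $\phi$. Hence $N\in\cP'(\phi)$, with light Jordan--H\"older factors. This proves (a).

(b) Choose finitely many $\psi$ modulo $\Z$ such that the intervals $(\psi+\frac14,\psi+\frac34)$ cover the line and the hearts $\cL=\cN_{\tau'}(\psi,\psi+1]$ are finite. After increasing $\psi$ slightly, these hearts are locally constant in $\tau'$.

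Let $E$ be heavy for $\sigma'$, with phase $\phi\in(\psi+\frac14,\psi+\frac34)$. Apply (b) to its heavy $\sigma$-stable factors. This presents $E$ as in Lemma \ref{abs}, and by (\ref{align}) we have $\sum\ell(B_i)=O(x)$, where $x=\Re_\phi Z_0(E)$. We obtain $N'\to E\to B'$ with $B'$ clean and $\ell(B')=O(x)$. Since $E$ is stable, $N'$ has phases at most $\phi$.

The functor $\Hom(E,-)$ is left exact on $\cL$, and so equals $\Hom(N'',-)$ for some $N''\in\cL$. By stability again, $N''$ has phases greater than $\phi$. The composite $N'\to N''$ induces $\Hom(E,Q)\to\Hom(N',Q)$, whose kernel and cokernel have dimension $O(\ell(B'))$. Thus $[N']-[N'']=O(x)$. But
$$\Im_\phi Z_{\tau'}(N')\le0\le\Im_\phi Z_{\tau'}(N''),$$
so both sides are $O(x)$. Let $N\subset N'$ be the HN part with phases $>\phi-\eta$. Then $\Im_\phi Z_{\tau'}(N)=O(x)$, and $N'/N$ has length $O(x)$. The cone $B$ of $N\to E$ is an extension of $B'$ by $N'/N$. This is the required triangle. After shrinking $\rho$, (\ref{align}) holds for $\sigma'$.

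(c) We already know (c) with $2\eta$ in place of $\eta$. Let $E\in\cP'(\phi)$, and let $\overline D\to\overline E$ be the first HN factor of $\overline E$, of phase $\psi$. Lift it to a map $D\to E$. Discarding light factors at the bottom of the $\sigma'$-filtration of $D$, we get a triangle $D'\to D\to D''$, with $D''$ heavy of some phase $\phi''$ and $D'\in\cP'(\ge\phi'')$. Since $D\to E$ is non-zero, $\phi''\le\phi$.

Suppose $\psi>\phi''$. The phases of $\overline{D'}$ are at least $\phi''-2\eta$, so $\overline{D''}[-1]$ is not a summand of it. Hence $\overline D\to\overline{D''}$ is non-zero, and $\psi\le\phi''+2\eta$. Now $\overline{D'}$ is an extension of $\overline D$ by $\overline{D''}[-1]$, so its phases lie in $[\psi-4\eta,\psi]$. It follows that $\Im_\psi Z_0(D'')\ge0$, and (\ref{align}) gives $\psi\le\phi''+\eta$. In all cases $\psi\le\phi+\eta$. The lower bound is dual.

{\em Step 4: conclusion.} The norms $\|\cdot\|_\tau$ are locally uniformly equivalent. So Step 3 shows that the reached points are open and closed in $\Sigma$. Hence all points are reached, and adapted stability conditions exist with constants uniform on compact sets.

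Suppose $\sigma_1$ and $\sigma_2$ have the same charge, satisfy (a) for the same $\tau$, and satisfy (c) with $2\eta$. Let $E_j$ be $\sigma_j$-semistable of phase $\phi_j$, with $\phi_1>\phi_2+4\eta$. Any map $E_1\to E_2$ vanishes in the quotient, so it factors through a light object. It then factors through the part of that object with phases $\ge\phi_1$, and is therefore zero. By symmetry the distance is at most $4\eta$, and $\sigma_1=\sigma_2$ by (F1).

This uniqueness defines $\sigma(\tau,Z)$. It also gives continuity, since small deformations satisfy (a) by Step 3, and (c) with $2\eta$. Finally, a product $\Phi$ of twists fixes $Z_0$ and satisfies $\overline{\Phi E}\cong\overline E$. So $\Phi\,\sigma(\tau,Z)$ satisfies (a) for $\Phi\tau$, and (c). By uniqueness it equals $\sigma(\Phi\tau,Z\circ\Phi^{-1})$. \qed

\section{The conifold point}\label{s:con}

\subsection{Large volume}

We recall tilt stability \cite{BMT,BMS}. Let $\cB_\beta$ be the heart generated by the sheaves with all slopes $>\beta$ and the shifts $G[1]$ of torsion-free sheaves with all slopes $\le\beta$. Torsion sheaves have slope $+\infty$. For an integer $s\ge2$ put
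$$\cB=\cB_{-s},\qquad J=b+sH^3\rk,\qquad I=e+sb,\qquad\nu=I/J,$$
with $\nu=+\infty$ if $J=0$. This is the tilt slope with parameters $\alpha=-\beta=s$. Let $\cA=\langle\cB_{\nu\le0}[1],\cB_{\nu>0}\rangle$ be the second tilt. The objects $\O$ and $\O(-k)[1]$, for $k>s$, are $\nu$-stable \cite[Corollary 3.11]{BMS}.

Write $\ch^\beta=\exp(-\beta H)\ch$ and $r=H^3\rk$. By \cite[Theorem 3.5]{BMS}, $\nu$-semistable objects satisfy $\overline\Delta:=J^2-2rH\ch_2^\beta\ge0$ and $H\Delta+CJ^2\ge0$. With the Hodge index theorem these give
\begin{equation}\label{tsupp}
|\rk|+\|\ch_1^\beta\|\le C(J+|I|),
\end{equation}
where $C$ is independent of $s$.

\begin{prop}\label{lv}
For large $s$ there is $\sigma_*=(\cA,Z_*)\in\Stab^\dagger(X)$ with $\Im Z_*=I$, such that $\Re Z_*+\chi$ is a linear function of $\rk$, $\ch_1$ and $e$. Moreover $\Re Z_*>0$ on $\nu$-semistable objects with $|\nu|\le1$, and $\O$ is $\sigma_*$-stable of phase $0$.
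\end{prop}

\begin{proof}
Li's stability conditions form a continuous family in real parameters $a\gg0$ and $\beta$ \cite{LLL}, with full support \cite{Ch}. Their charges are
$$-\ch_3^\beta-\gamma\ch_1^\beta+\tfrac{a^2}2H^2\ch_1^\beta+ia\big(H\ch_2^\beta-\tfrac{\alpha^2}2r\big),$$
where $\gamma$ is a fixed curve class and $\alpha^2=a^2/3-2H\gamma/H^3$. For rational $a$ and $\beta$, the heart is the double tilt with parameters $\alpha,\beta$ \cite[Theorem 1.2]{CF}. Take $\beta=-s$, and choose the real number $a$ so that $\alpha=s$.

By \cite[Theorem 1.1]{LLPZ}, $\nu$-semistable objects satisfy
$$6J\big(\ch_3^\beta-C\overline\Delta{}^{1/2}\big)\le s^2\overline\Delta+4(H\ch_2^\beta)^2=s^2J^2+2s^2rI+4I^2,$$
with $C$ independent of $s$. For $|\nu|\le1$ we have $|r|\le2J/s$ and $\overline\Delta\le2J^2$, so $\ch_3^\beta\le(s^2/6+O(s))J$. Since $a^2/2=3s^2/2+O(1)$, (\ref{tsupp}) shows that the real part is positive on these objects. In particular the charge is a stability function on $\cA$.

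Approximating $a$ by rational numbers shows that $\cB\subset\cP[-1,1]$ and $\cB_{\nu>0}\subset\cP[0,1]$. So $\cA\subset\cP[0,2]$, and $\cA$ is the heart by (F3). We rescale the imaginary part to get $Z_*$. Finally, $\O$ is $\nu$-stable of slope zero and $\Ext^1(\O_x,\O)=0$ for all points $x$. This makes $\O[1]$ simple in $\cA$ \cite[Lemma 2.3]{MP}.
\end{proof}

From now on $s$ is fixed, and constants may depend on it.

\subsection{The mass gap}

The use of universal extensions to bound cohomology is taken from \cite{Li19}; see also \cite{FKLR}.

\begin{lem}\label{rank}
Let $U\in\cB$ have all HN slopes in $[-1,1]$, and suppose that $I\ge-y$ on its quotients, where $y\ge0$. Put $t=|b(U)|+y$. Then
$$b(U)\ge-Cy,\qquad\rk U\ge-Ct,\qquad\rk U+h^2(U)-h^3(U)\le Ct.$$
\end{lem}

\begin{proof}
Let $G^-$ and $G$ be the HN quotients of the sheaf $\cH^0(U)$ with slopes $\le0$ and $\le1$. Both are quotients of $U$ in $\cB$. Bogomolov's inequality gives
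\begin{equation}\label{bog}
I\le sb/2\quad\text{on sheaves with all slopes in }(-s,0].
\end{equation}
So $|b(G^-)|\le2y/s$. All other slope HN factors of $\cH^0(U)$ and $\cH^{-1}(U)$ contribute non-negatively to $b(U)$. This proves the first inequality, and shows that the sum of $|b|$ over all factors is at most $Ct$. Hence $\cH^{-1}(U)$ and the kernel of $\cH^0(U)\to G$ have rank at most $Ct$, which proves the second. Also $-e(G)\le y+sb(G)$, so $\cE(G)\le Ct$.

Fix $k>s$ with $\nu(\O(-k)[1])<-1$. Then $\Ext^1(G,\O(-k))=0$, and Proposition \ref{sect} gives
$$\rk U\le\hom(U,\O)+Ct.$$
Apply this to the universal extension $0\to\O^{h^2(U)}\to\hat U\to U\to0$, where $h^2(U)=\ext^1(U,\O)$. It satisfies the hypotheses with the same $y$ and $t$. Since $\hom(\hat U,\O)=\hom(U,\O)=h^3(U)$, we get the third inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By Theorem \ref{crit} it is enough to prove (\ref{gap}) for $R_A=-\chi+Ab$. Let $E\not\cong\O$ be $\sigma_*$-stable with $|\phi|<1/2$. Put $y=|I(E)|$ and $t=|b(E)|+y$. We use the $\nu$-HN factors of the two $\cB$-cohomology objects of $E$. The sum of $|I|$ over them is $y$.

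Suppose $\phi\le0$, so that $E[1]\in\cA$. The factors with $\nu\in(0,1]$ form a quotient of $E[1]$. By Proposition \ref{lv} it would have phase $<1/2$, so it is zero. The factors with $\nu\in[-1,0]$ form a subobject $U[1]$, with quotient $M[1]$. If $\phi>0$, then in the same way there are no factors with $\nu\in[-1,0]$, and those with $\nu\in(0,1]$ form a quotient $U$ of $E$, with kernel $M$.

In both cases the factors of $M$ have $J\le|I|$. By (\ref{tsupp}), the invariants $\rk$, $\ch_1$ and $e$ of $M$ are $O(y)$. Applying (\ref{tsupp}) to $U$ as well gives
\begin{equation}\label{rechi}
|\Re Z_*(E)+\chi(E)|\le C(|\rk E|+t).
\end{equation}
Lemma \ref{rank} applies to $U$, and we claim that it yields
\begin{equation}\label{chirk}
b(E)\ge-Cy,\qquad\chi(E)+|\rk E|\le Ct.
\end{equation}
The first inequality is immediate, and so is $\rk E\ge-Ct$. If $\phi\le0$, then $\Hom(\O,E)=0$, so $h^0(U)=0$ and $\chi(U)\le h^2(U)-h^3(U)\le Ct-\rk U$. Also $\Re Z_*(M)\ge0$, so $\chi(M)\le Cy$. If $\phi>0$, then $h^3(U)=\hom(U,\O)=0$, so $|\rk E|\le Ct$. Then $\chi(E)\le Ct$ by (\ref{rechi}). This proves (\ref{chirk}).

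By (\ref{rechi}) and (\ref{chirk}), there are positive constants with $\Re Z_*(E)\le C_1(-\chi+A_0b)(E)+C_2y$. Since $b(E)\ge-Cy$, for every $A\ge A_0$ we get
$$R_A(E)\ge\Re Z_*(E)/C_1-C_Ay.$$
As $y=|Z_*(E)|\sin\pi|\phi|$, this gives (\ref{gap}) for small $\eta_0$.
\end{proof}

\section{Geometric engineering}\label{s:sw}

\subsection{The model}

Let $\pi\colon X\to\P^1$ be as in Theorem \ref{t2}. Put
$$S_1=\O,\qquad S_2=\O(-F)[1],\qquad\lambda=H^2F,\qquad d=HF\ch_1 .$$
From $0\to\O\to\O(F)\to\O_F\to0$ and Serre duality we find that $H^*(\O(F))=\C^2$, in degree $0$. So $\Ext^*(S_2,S_1)=\C^2$, in degree $1$. The forms $d$, $e$ and
$$R_\infty=-\chi+2b/\lambda$$
vanish on $S_1$ and $S_2$.

We will use the Brill--Noether slope $\nu_0=e/b$ on $\cB_0$ \cite{Li19}, with $\nu_0=+\infty$ if $b=0$. It has HN filtrations, because $\cB_0$ is noetherian and $b$ is discrete. The object $\O[1]$ is simple in $\cB_0$. For $k>0$, the objects $\O(k)$ and $\O(-k)[1]$ are semistable of slopes $\pm k/2$, as one sees by letting $\alpha\to0$ in tilt stability. Let $\mathcal W_m\subset\cB_0$ consist of the objects with all HN slopes in $[-m,m]$.

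For $U\in\mathcal W_m$, the universal map to $\O[1]$ and the universal extension give exact sequences
$$0\to\hat U\to U\to\O[1]^{h^2(U)}\to0,\qquad0\to U\to\check U\to\O[1]^{h^0(U)}\to0 .$$
Both $\hat U$ and $\check U$ have the same $b$, $d$ and $e$ as $U$. They lie in $\mathcal W_m$, because $\O[1]$ is simple, has $b=e=0$, and is a subobject of neither. The cohomology of $U$ lies in degrees $-1,\dots,2$, so
\begin{equation}\label{cliff}
\chi(U)\le h^0(U)+h^2(U)=\rk\hat U-\rk\check U\le\rk\cH^0(\hat U)+\rk\cH^{-1}(\check U).
\end{equation}

For $U\in\cB_0$, order the stable factors $G_i$ of $\cH^0(U)/{\rm torsion}$ by increasing $|\mu|$, and separately those of $\cH^{-1}(U)$. An initial segment forms a quotient of $U$ in the first list, and after a shift a subobject in the second. Suppose $e\ge-y-\delta b$ on quotients of $U$, and $e\le y+\delta b$ on subobjects. Summation by parts then gives, for each list and any non-increasing weights $w_i>0$,
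\begin{equation}\label{abel}
\sum w_i\big(e(G_i)+\delta|b(G_i)|\big)\ge-w_1y .
\end{equation}

\begin{lem}\label{bn}
(i) For $U\in\mathcal W_m$, all $G_i$ have $|\mu|\ge c_m$, and $\chi(U)+|\rk U|\le C_mb(U)$.

(ii) Every $\nu_0$-semistable $U$ satisfies $\|\ch_1U\|\le C(b(U)+|e(U)|)$.
\end{lem}

\begin{proof}
(i) Let $G$ be the first factor in either list. Its slope is non-zero. If $|\mu(G)|\le1$, then $\cE(G)\le(1+m)|b(G)|$. Fix $k>2m$. In the first list $\Ext^1(G,\O(-k))=\Hom(G,\O)=0$. In the second $H^1(G(-k))=H^0(G)=0$. So Proposition \ref{sect} gives $\rk G\le C_m|b(G)|$. This bounds the slopes away from zero. The cohomology sheaves of $U$, $\hat U$ and $\check U$ therefore have rank at most $C_mb(U)$. Now use (\ref{cliff}).

(ii) Take $y=|e(U)|$, $\delta=0$ and $w_i=1/\max(1,|\mu(G_i)|)$ in (\ref{abel}). This gives $\sum w_i\cE(G_i)\le b(U)+2y$, summed over both lists. We also have $\|\ch_1G_i\|\le C(|b(G_i)|+w_i\cE(G_i))$. For $|\mu|\le1$ this is Proposition \ref{sphere}. For $|\mu|>1$ it follows from $\|\ch_1\|^2\le C\rk\cdot\cE$. The torsion subsheaf has effective $\ch_1$, which is bounded by its degree.
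\end{proof}

\subsection{Aligning the monopole and the dyon}

To apply Theorem \ref{crit} we need a stability condition with imaginary part $e$. Let $\cA'$ be the tilt of $\cB_0$ at $\nu_0=0$, generated by the objects with slopes $>0$ and the shifts of those with slopes $\le0$.

\begin{prop}\label{al}
For suitable large $A$ and small $\epsilon>0$, the pair $\sigma'=(\cA',R_A+\epsilon\rk+ie)$ lies in $\Stab^\dagger(X)$. Every $E\in\cP'(-\frac1{10},\frac1{10})$ has $R_A(E)\ge0$. If moreover $\Hom(\O,E)=0$ or $\Hom(E,\O)=0$, then $R_A(E)\ge c\,\ell(E)$. The object $S_1$ is stable and $S_2$ is semistable, both of phase $0$.
\end{prop}

\begin{proof}
We first show that $\cA$ is the tilt of $\cB_0$ at $\nu_0=-s$. The heart $\cB_0$ is the tilt of $\cB$ at the torsion-free class of sheaves with slopes in $(-s,0]$. By (\ref{bog}) this class lies in $\cB_{\nu\le0}$. So $\cA$ is the tilt of $\cB_0$ at the torsion pair $(\cB_0\cap\cA,\cB_0\cap\cA[-1])$. Objects of $\cB_0$ with $b=0$ lie in $\cA$. Objects of $\cB_0\cap\cA$ with $I=0$ have $b=0$, again by (\ref{bog}). Hence $\nu_0>-s$ on the first class and $\nu_0\le-s$ on the second, as claimed.

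Put $R_1=R_A+\epsilon\rk$. For large $A$ and small $\epsilon$, Lemma \ref{real} gives $\sigma_1=(\cA,Z_1)$ with $Z_1=R_1+iI$. Let $m>s$ and $A>C_m$. By Lemma \ref{bn}, $R_1\ge(A-C_m)b$ on $\mathcal W_m$.

Let $E\in\cA$ be $\sigma_1$-semistable. Its factors with $\nu_0\in[-m,-s]$ form a subobject, and those with $\nu_0\in(-s,m]$ form a quotient. The others satisfy $(m-s)b\le|I|$. So (F2) gives
$$|b(E)|\le\Big(\frac2{A-C_m}+\frac1{m-s}\Big)|Z_1(E)|.$$
Choose $m$, and then $A$, so that $\|sb\|_{\sigma_1}<\sin(\pi/10)$. By (F1) there is $\sigma'$ with charge $R_1+ie$ at distance $<1/10$ from $\sigma_1$.

This charge is a stability function on $\cA'$: we have $R_1>0$ on $\mathcal W_0$, and $R_1<0$ on the objects of $\cB_0$ with $b=e=0$, since they lie in $\cA$. The heart $\cA'$ is generated by objects of $\cA$ and by $U[1]$, where $U$ has slopes in $(-s,0]$. Subobjects of such a $U$ in $\cA$ again have slopes in $(-s,0]$, so $U$ has $\sigma_1$-phases $<1/2$. Thus $\cA'\subset\cP'(-1,2]$, and $\cA'$ is the heart of $\sigma'$ by (F3).

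For small $\epsilon$, Lemma \ref{real} gives $R_A\ge c\,\ell$ on the $\sigma_1$-stable objects other than $\O$ with $|\phi|<1/5$. So for $E\in\cP'(-\frac1{10},\frac1{10})$, Lemma \ref{abs} gives a triangle $\O^n\to E\to B$ with $\ell(B)\le CR_A(E)$. If $\Hom(\O,E)=0$ then $n=0$, and if $\Hom(E,\O)=0$ then $n\le\ext^1(B,\O)$. This proves the claims about $R_A$. Since $\O\in\cP'(0)$ and $R_A(\O)=0$, it also shows that $\O$ is stable.

It remains to treat $S_2$. For a stable factor $G_i$ of rank $n_i$ and non-zero slope, put $x_i=b(G_i)/(\lambda n_i)$ and $\cE_i=\cE(G_i(-x_iF))\ge0$. Since $F^2=0$,
\begin{equation}\label{dx}
x_i\,d(G_i)=e(G_i)+\cE_i .
\end{equation}
Let $D\subset S_2$ be the HN part with $\nu_0>0$. The quotient is non-zero and has the form $K[1]$, with $K$ a torsion-free sheaf. It follows that $D$ is the sheaf $K/\O(-F)$, so $d(D)=d(K)$ and $e(D)=e(K)$. Torsion sheaves have $d\ge0$. Summing (\ref{dx}) by parts, with weights $1/|x_i|$, gives $d(D)\ge0$ and $-d(K)\ge e(K)/\max|x_i|$. Hence $e(D)\le0$, which forces $D$ to be zero-dimensional. Then $\Hom(D,S_2)=0$, so $D=0$. Thus $S_2\in\mathcal W_0\subset\cP'(0)$.
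\end{proof}

\subsection{The mass gap}

Let $E$ be $\sigma'$-stable of phase $\phi$. We say that $E$ has {\em type $-$} if $\phi\le0$ and $\Hom(S_1\oplus S_2,E)=0$. It has {\em type $+$} if $\phi\ge0$ and $\Hom(E,S_1\oplus S_2)=0$.

\begin{prop}\label{k3}
Let $R=R_\infty+A'd$ with $A'$ large. There are $c,\eta_0>0$ such that $R(E)\ge c\,\ell(E)$ for all $E$ of either type with $|\phi|<\eta_0$.
\end{prop}

\begin{proof}
Consider sequences of such objects with $\phi\to0$. The limit points of $[E]/\ell(E)$ form a compact set. It suffices to show that $d\ge0$ on this set, and that $R_\infty>0$ where $d=0$. So fix a sequence of one type with $[E]/\ell(E)$ convergent. Write $o$ for any quantity that is $o(\ell(E))$. We have $e(E)=o$, so we can choose $\delta\to0$, $\delta>0$, with $e(E)/\delta=o$.

{\em Reduction to small slopes.} Decompose $E$ as in the proof of Theorem \ref{t1}, now with $\nu_0$ and the interval $[-\delta,\delta]$. We obtain a triangle $U\to E\to M$ if $\phi\le0$, and $M\to E\to U$ if $\phi>0$. Here $U\in\mathcal W_\delta$, the phases of $M$ lie between $0$ and $\phi$, and the factors of $M$ have $|\nu_0|>\delta$. By Lemma \ref{bn}(ii), $\ch_1M=o$. By Proposition \ref{al}, $R_A(M)\ge0$, so $\chi(M)\le o$.

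In type $-$ we have $\Hom(S_i,U)=0$, and in type $+$ we have $\Hom(U,S_i)=0$. For $\phi=0$ this uses that $E[1]$ is simple in $\cA'$, so that $U$ is $E$ or $0$.

Apply (\ref{abel}) and (\ref{dx}) with $y=0$ and $w_i=1/|x_i|$. The total rank of the $G_i$ is at most $Cb(U)$, by Lemma \ref{bn}(i). Hence
\begin{equation}\label{dpos}
d(U)\ge\sum\cE_i/|x_i|-C\delta\,b(U),
\end{equation}
with the sum over both lists. The same holds for the factors of $\hat U$ and of $\check U$. In particular $d\ge0$ in the limit. From now on assume $d(E)=o$.

{\em The slopes concentrate at integers.} Let $G$ be the quotient of $\cH^0(\hat U)$ formed by the factors with $x_i\le3/2$. Let $K\subset\cH^{-1}(\check U)$ be formed by those with $x_i\ge-3/2$. For these factors (\ref{dpos}) gives $\sum\cE_i=o$. Since $F$ is primitive, Proposition \ref{sphere} gives $\cE_i\ge cn_i\dist(x_i,\Z)^2$. Lemma \ref{bn}(i) keeps $x_i$ away from $0$. Therefore $\sum n_i(|x_i|-1)^2=o$, and by Cauchy--Schwarz $\sum n_i\big||x_i|-1\big|=o$. It follows that
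\begin{equation}\label{ranks}
\rk\cH^0(\hat U)\le b(U)/\lambda+o,\qquad\rk\cH^{-1}(\check U)\le b(U)/\lambda+o .
\end{equation}
By (\ref{en}) it also follows that $G(-F)$ and $K(F)$ have $\cE=o$ and $b=o$.

{\em One of the two bounds improves.} Fix an exact sequence of vector bundles $0\to\O(F)\to\O(j)^p\to V\to0$, and then a large $k$. Slope stability gives $\Hom(G,V(-k))=0$ and $H^0(K\otimes V(-k))=0$. Stability for $\nu_0$ gives $\Ext^1(G,\O(j-k))=0$ and $H^1(K(j-k))=0$. Hence
$$\Ext^1(G(-F),\O(-k))=0,\qquad H^1(K(F)(-k))=0.$$
Proposition \ref{sect} now gives $\rk G\le\hom(G,\O(F))+o$ and $\rk K\le h^0(K(F))+o$.

In type $-$ we have $\check U=U$ and $H^0(K(F))\subset\Hom(S_2,U)=0$. So $\rk K=o$. In type $+$ we have $\Hom(\hat U,S_1)=0$ for degree reasons. We also have $\Hom(\hat U,S_2)=0$, because $\Hom(U,S_2)=\Hom(\O,S_2)=0$. As $\O(F)$ is an extension of $S_2$ by $S_1^2$, we get $\Hom(G,\O(F))=0$. So $\rk G=o$.

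In either case, one of the bounds (\ref{ranks}) improves to $2b(U)/(3\lambda)+o$. By (\ref{cliff}), $\chi(E)\le5b(E)/(3\lambda)+o$. Equivalently,
$$b(E)\le3\lambda R_\infty(E)+o .$$
We may assume $A>2/\lambda$. Proposition \ref{al} then gives
$$c\,\ell(E)\le R_A(E)=R_\infty(E)+(A-2/\lambda)\,b(E)\le(3\lambda A-5)R_\infty(E)+o .$$
So $R_\infty>0$ in the limit.
\end{proof}

We can now see that $S_2$ is stable. Otherwise, let $E\not\cong\O$ be one of its Jordan--H\"older factors. Non-zero maps $S_2\to E$ and $E\to S_2$ would compose to a non-zero, non-invertible endomorphism. So $E$ has one of the two types, and $R(E)>0$. Since $R(S_2)=R(\O)=0$, all factors must be $\O$. This contradicts $b(S_2)\ne0$.

Every heavy $\sigma'$-stable object therefore has one of the two types. So Proposition \ref{k3} is the inequality (\ref{gap}) for $\sigma'$, $S_1$ and $S_2$.

\subsection{The soliton spectrum}\label{s:spec}

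It remains to check the hypothesis on $\Sigma$ and to list the light branes. This is the familiar representation theory of the Kronecker quiver; compare \cite{AK,BS}.

Call two spherical objects $(\mathsf A,\mathsf B)$ a {\em Kronecker pair} if $\Ext^*(\mathsf B,\mathsf A)=\C^2$, in degree $1$. Their extension closure is the category of Kronecker representations. Its four simple tilts are generated by the pairs
$$(\mathsf B,\mathsf A[-1]),\quad(\mathsf B[1],\mathsf A),\quad T_{\mathsf A}^{-1}(\mathsf B,\mathsf A[-1]),\quad T_{\mathsf B}(\mathsf B[1],\mathsf A),$$
which are again Kronecker pairs.

If $\phi(\mathsf A)\ge\phi(\mathsf B)$ in such a heart, only $\mathsf A$ and $\mathsf B$ are stable. Otherwise the stable objects are the indecomposables of dimension $(n,n\pm1)$ and the $\P^1$ of indecomposables of dimension $(1,1)$. Their phases accumulate only at the phase of the latter. So for $\tau\in\Sigma$, and all but at most one $\psi$ modulo $\Z$, the heart $\cN_\tau(\psi,\psi+1]$ is obtained by a shift and finitely many simple tilts. It is therefore finite.

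Each simple tilt is realized by rotating a suitable charge, so $\Sigma$ is connected. Tilting twice in the same direction at $S_i$ applies $T_{S_i}^{\pm1}$, so these twists preserve $\Sigma$. Theorem \ref{crit} now applies. The composition formula $\mathbf H\cong T_{\O(-F)}T_\O$ of \cite{AHK}, a case of the factorization theorem for spherical functors in \cite{HLS}, shows that $\mathbf H$ is a monodromy too. This proves Theorem \ref{t2}. \qed

By (M1) and (M2), the following lists give, up to shift, all stable branes on $X$ below the mass gap. They agree with the field theory \cite{SW,FB}. Put $\theta=\phi(S_2)-\phi(S_1)$.

\subsubsection{Weak coupling region}

For $0<\theta<1$ the light stable branes are the dyons $\pi^*\O_{\P^1}(n)$, for $n\in\Z$, and the W-bosons $\pi^*\O_p$, for $p\in\P^1$. Since $\mathbf H(\pi^*z)=\pi^*z(-2)[-1]$, the monodromy $\mathbf H$ preserves this list up to shift. It is the Seiberg--Witten monodromy at infinity.

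\subsubsection{Strong coupling region}

For $-1\le\theta\le0$ only the monopole $\O$ and the dyon $\O(-F)$ survive.

\subsubsection{Returning to weak coupling}

For $-2<\theta<-1$ the pair $(S_2[1],S_1)$ binds. The W-bosons are now the cones of the non-zero maps $\O[-1]\to\O(-F)[2]$. Since $T_{S_2}$ takes this pair to $(\O(-F),\O(-2F)[1])$, the new spectrum is the image of the first under $T_{\O(-F)}^{-1}$. After tensoring with $\O(F)$, these are the exotic solitons proposed in \cite{AK,K}. They are therefore stable objects of the full category $\DC(X)$.

\end{document}
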